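\documentclass[11pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\def\eps{{\varepsilon}}
\def\vH{\vec{H}}
\def\vG{\vec{G}}
\def\Pr{\mathbb{P}}

\begin{document}
\title{Linear outdegree forces highly linked sets in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} \noindent
In graphs, an average degree which is linear in~$k$ forces a $k$-linked subgraph.
We prove a one-way analogue for digraphs: every digraph of minimum outdegree at
least~$Ck$ contains two sets of $k$ vertices such that any $k$ prescribed pairs,
repetitions allowed, can be joined from the first set to the second by internally
disjoint dipaths. More generally, minimum outdegree $Ch^7m$ forces a subdivision of
every acyclic digraph with $m$ edges, no isolated vertices and no dipath of length
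greater than~$h$. The linear dependence on~$m$ is best possible. This extends the
theorem of Bollob\'as--Thomason and Koml\'os--Szemer\'edi to digraphs and also implies
Mader's conjecture on transitive tournaments. In addition, we show that minimum
outdegree~$4k$ forces $k$ internally disjoint dipaths from some vertex to another.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Mader~\cite{Mader67} proved that a graph of sufficiently large average degree contains
a subdivision of the complete graph~$K_\ell$. The correct order of magnitude is~$\ell^2$,
as was shown by Bollob\'as and Thomason~\cite{BT98} and independently by Koml\'os and
Szemer\'edi~\cite{KS96}. So the degree one needs is proportional to the number of paths
one has to find. In the same spirit, an average degree which is linear in~$k$ forces a
$k$-connected subgraph~\cite{Mader72} and even a $k$-linked one~\cite{BT96}.

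For digraphs the natural hypothesis is large minimum outdegree, and one has to ask for
less. Indeed, Thomassen~\cite{T85} found digraphs of arbitrarily large minimum outdegree
in which every directed cycle is odd. These contain no subdivision of the complete digraph
of order~$3$. Mader proposed that no such obstruction exists for acyclic digraphs.

\begin{conj}[\textbf{Mader~\cite{Mader85}}]\label{conj:Mader}
For each~$\ell$, all digraphs of sufficiently large minimum outdegree contain a
subdivision of the transitive tournament of order~$\ell$.
\end{conj}

Mader~\cite{Mader96} settled the case $\ell=4$. He also proved that sufficiently large
minimum outdegree forces $k$ internally disjoint dipaths from some vertex to
another~\cite{Mader95}. Aboulker et al.~\cite{ACHLMT} obtained subdivisions of
in-arborescences, and Gishboliner, Steiner and Szab\'o~\cite{GSS} obtained subdivisions
of all oriented cycles (see~\cite{ZC} for recent work on cycles with two blocks).
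Lochet~\cite{Lochet} proved the version of Conjecture~\ref{conj:Mader} for immersions.
K\"uhn, Osthus and Young~\cite{KOY} considered dense digraphs. They showed that a digraph
of order~$n$ and minimum outdegree~$d$ contains at least $d^2/(4n)$ vertices, each of which
sends at least $d^2/(4n)$ internally disjoint dipaths to each of the others, and they used
this to find complete subdivisions when $d$ is somewhat larger than~$n^{3/4}$. They also
pointed out that no digraph version of the connectivity theorem in~\cite{Mader72} was known.

Our main result provides a one-way version. It yields linkedness rather than just
connectivity, the bound is linear, and the order of the digraph plays no role. Let
$U_0,\dots,U_h$ be disjoint sets of vertices in a digraph. We call $(u,y)$ a
\emph{forward pair} if $u\in U_i$ and $y\in U_j$ for some $i<j$. The sequence
$U_0,\dots,U_h$ is \emph{$k$-linked} if for any $k$ forward pairs
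$(u_1,y_1),\dots,(u_k,y_k)$, not necessarily distinct, there are dipaths $Q_1,\dots,Q_k$
such that $Q_s$ runs from~$u_s$ to~$y_s$ and such that their sets of inner vertices are
nonempty, pairwise disjoint and disjoint from $U_0\cup\dots\cup U_h$.

\begin{thm}\label{thm:linked}
Let $h,k\ge 1$ be integers. Every digraph of minimum outdegree at least $2^{31}h^7k$
contains a $k$-linked sequence $U_0,\dots,U_h$ with $|U_0|=\dots=|U_h|=k$.
\end{thm}

The \emph{height} of an acyclic digraph is the number of edges on a longest dipath.

\begin{cor}\label{cor:subdiv}
Let $\vH$ be an acyclic digraph of height~$h\ge 1$ which has $m$ edges and no isolated
vertices. (Parallel edges are allowed in~$\vH$.) Then every digraph of minimum outdegree
at least $2^{31}h^7m$ contains a subdivision of~$\vH$.
\end{cor}

The linear dependence on~$k$ and~$m$ is best possible, since $k$ internally disjoint
dipaths with a common first vertex need outdegree~$k$. Thomassen's digraphs show that the
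restriction to forward pairs cannot be dropped.

Already the case $h=1$ contains the theorem of~\cite{BT98,KS96}, and so we obtain a new
and short proof of it. To see this, pass to a subgraph of large minimum degree, replace
each edge by two opposite edges, and let $\vH$ arise from~$K_\ell$ by subdividing every
edge once and orienting all edges towards the original vertices. The case $h=1$ also shows
that the minimum outdegree which forces a subdivision of~$K_{\ell,\ell}$, with all edges
oriented from one class to the other, has order exactly~$\ell^2$. (For the lower bound,
take a random graph on $\lfloor\ell^2/5\rfloor$ vertices with edge probability~$1/2$. With
high probability at least $\ell^2/4$ edges are missing between any two disjoint
$\ell$-sets.)

Corollary~\ref{cor:subdiv} implies Conjecture~\ref{conj:Mader}, with the
bound~$2^{30}\ell^9$. We have not been able to remove the dependence on the height. So we
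do not obtain the quadratic bound for transitive tournaments which the undirected case
suggests. For Mader's problem on local connectivity~\cite{Mader85,Mader95}, where we know
of no earlier linear bound, a separate argument gives a small constant.

\begin{thm}\label{thm:local}
Let $k\ge 1$ be an integer. Every digraph of minimum outdegree at least~$4k$ contains
distinct vertices $x,y$ and $k$ internally disjoint dipaths from~$x$ to~$y$.
\end{thm}

The key to Theorem~\ref{thm:linked} is Lemma~\ref{lemma:weights}. It uses a fixed point
argument to construct a random walk which is unlikely to visit any given vertex, but which
runs for so long that two independent copies have comparatively many expected meetings.
From this walk we obtain an auxiliary digraph which is dense with respect to a suitable
measure (Lemma~\ref{lemma:dense}). Its edges correspond to well-spread random walks
in the original digraph, and the local lemma turns linearly many of them into internally
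disjoint dipaths. This reduces the problem to a dense one, where, as in~\cite{KOY}, the
connections can be chosen greedily.

Some of the tools are familiar from undirected graphs. The quantity by which we measure
spread is the usual energy of a random path~\cite{LP}, taken over vertices instead of
edges. Sets of small effective resistance in graphs were found in~\cite{AALO}. Random
walks and the local lemma have been used to find disjoint paths in expanders~\cite{BFU},
and random walks have also been used to find complete minors~\cite{KN}.

\section{Proof of Theorem~\ref{thm:linked}}\label{sec:linked}

We first fix some terminology. Digraphs are finite and nonempty. Except for~$\vH$ in
Corollary~\ref{cor:subdiv}, they have no loops or parallel edges, but opposite edges are
allowed. A \emph{walk} from~$v_0$ to~$v_q$ is a sequence $v_0v_1\dots v_q$ with $q\ge 1$ in
which each $v_{i-1}v_i$ is an edge. Vertices may be repeated. Its \emph{inner vertices} are
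$v_1,\dots,v_{q-1}$. An ordered pair $(u,y)$ of vertices is \emph{$r$-spread} if there is a
probability distribution on the walks~$W$ from~$u$ to~$y$ such that
$$\sum_{z}\Pr(z\text{ is an inner vertex of }W)^2\le r.$$
For a matrix~$\Gamma$ whose rows and columns are indexed by vertices, $\Gamma_u$ denotes
the row of~$u$ and $\|\Gamma_u\|$ its Euclidean norm. Besides Brouwer's fixed point theorem
we need the local lemma in the following form.

\begin{thm}[\textbf{Erd\H{o}s and Lov\'asz~\cite{EL}}]\label{thm:LLL}
Consider finitely many events, each of which has probability at most~$p$ and is mutually
independent of all but at most~$\Delta$ of the others, where $\Delta\ge 1$. If
$4p\Delta\le 1$ then with positive probability none of the events occurs.
\end{thm}

The first lemma explains why spread pairs are useful.

\begin{lemma}\label{lemma:lift}
Let $Z$ be a set of at most $M$ vertices in a digraph. Suppose that we are given at
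most~$M$ ordered pairs, each of which consists of two distinct vertices of~$Z$ and is
$r$-spread. If $32rM\le 1$ then these pairs can be joined by dipaths whose sets of inner
vertices are pairwise disjoint and avoid~$Z$.
\end{lemma}
\begin{proof}
For each pair take a distribution which shows that it is $r$-spread. By the
Cauchy--Schwarz inequality, the walk has an inner vertex in~$Z$ with probability at most
$\sqrt{rM}\le 1/2$. Condition on this not happening. Then all probabilities grow by a
factor of at most~$2$, so the sum in the definition of spread is now at most~$4r$.

Choose the walks independently from these conditional distributions. By Cauchy--Schwarz
again, two given walks share an inner vertex with probability at most~$4r$. This event is
mutually independent of all the corresponding events which involve neither of the two walks,
and at most $2M$ events involve one of them. Since $4\cdot 4r\cdot 2M\le 1$,
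Theorem~\ref{thm:LLL} gives a choice in which no two walks share an inner vertex. Finally,
shorten each walk to a dipath.
\end{proof}

To find spread pairs we construct a random walk which may stop at each step. In the next
lemma $P$ is its transition matrix, and $\Gamma(u,v)$ is the expected number of visits
to~$v$ at positive times if the walk starts at~$u$. The idea is that $u$ gives little
weight to an edge~$uv$ if the walk is already likely to reach~$v$ from~$u$ by a longer route.

\begin{lemma}\label{lemma:weights}
Let $a\ge 1$ and let $\vG$ be a digraph with vertex set~$V$ in which every vertex has
outdegree exactly $d\ge 1$. There is a nonnegative $V\times V$ matrix~$P$, with all row
sums at most~$1$ and with $P(u,v)=0$ unless $uv$ is an edge, such that
$\Gamma:=\sum_{q\ge 1}P^q$ converges and
\begin{itemize}
\item[{\rm (i)}] $\Gamma(u,v)\le 2a/d$ for all $u,v\in V$,
\item[{\rm (ii)}] $a^2/d\le \max_{u\in V}\|\Gamma_u\|^2\le 2a^2/d$.
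\end{itemize}
\end{lemma}
\begin{proof}
Put $\alpha:=2a/d$. Fix a continuous function $\chi:[0,\infty)\to[0,1]$ which equals~$1$ on
$[0,a^2/d]$ and vanishes on $[2a^2/d,\infty)$. Let $\mathcal K$ be the set of all pairs
$(P,\Gamma)$ of $V\times V$ matrices such that $P$ is nonnegative, is supported on the
edges and has row sums at most~$1$, while all entries of~$\Gamma$ lie in $[0,\alpha]$. This
set is nonempty, compact and convex. For $(P,\Gamma)\in\mathcal K$ all entries
of~$P\Gamma$ lie in $[0,\alpha]$. So the numbers
$$c(u,v):=\begin{cases}\alpha-(P\Gamma)(u,v)&\text{if $uv$ is an edge,}\\
0&\text{otherwise}\end{cases}$$
are nonnegative. Put $c(u):=\sum_v c(u,v)$ and
$$P'(u,v):=\chi\big(\|\Gamma_u\|^2\big)\,\frac{c(u,v)}{\max\{1,c(u)\}},\qquad
\Gamma'(u,v):=\min\{\alpha,(P+P\Gamma)(u,v)\}.$$
Then $(P,\Gamma)\mapsto(P',\Gamma')$ is a continuous map from~$\mathcal K$ to itself. By
Brouwer's theorem it has a fixed point $(P,\Gamma)$.

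At this point we have $P(u,v)\le c(u,v)$ for all $u,v$, so no entry of $P+P\Gamma$
exceeds~$\alpha$. Hence
\begin{equation}\label{eq:fixed}
\Gamma=P+P\Gamma.
\end{equation}
Iterating gives $\Gamma=P+\dots+P^q+P^q\Gamma$ for every~$q$. As all the terms are
nonnegative, $\sum_{q\ge1}P^q$ converges. Thus $P^q\to 0$, and so the sum of the series
is~$\Gamma$. This proves~(i).

If we had $\|\Gamma_u\|^2\ge 2a^2/d$ for some~$u$, then $P_u=0$ by the choice of~$\chi$,
and~(\ref{eq:fixed}) would give the contradiction $\Gamma_u=0$. This proves the upper bound
in~(ii). For the lower bound, note that $P^q\to 0$ implies that some row~$P_u$ has sum less
than~$1$. This sum equals $\chi(\|\Gamma_u\|^2)\min\{1,c(u)\}$. If the first factor is less
than~$1$ then $\|\Gamma_u\|^2>a^2/d$. Otherwise $c(u)<1$, and summing over the
outneighbours~$v$ of~$u$ gives
$$\sum_v\Gamma(u,v)\ge\sum_v(P\Gamma)(u,v)=d\alpha-c(u)>2a-1\ge a.$$
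There are $d$ summands, so Cauchy--Schwarz again yields $\|\Gamma_u\|^2\ge a^2/d$.
\end{proof}

Note that the bound in~(i) is linear in~$a$, whereas the bounds in~(ii) are quadratic. We
now use this gap to show that the spread pairs form a digraph in which one can take many
steps, each time with a dense set of choices.

\begin{lemma}\label{lemma:dense}
Let $d,t\ge 1$ be integers and put
$$\eps:=\frac{1}{16t^2}\ \ \ \ \text{and}\ \ \ \ r:=\frac{512t^4}{d}.$$
Let $\vG$ be a digraph of minimum outdegree at least~$d$. Then there are a probability
measure~$\nu$ on~$V(\vG)$ and nonempty sets $S_0,\dots,S_t\subseteq V(\vG)$ such that
\begin{itemize}
\item[{\rm (i)}] $\nu(z)\le 4/d$ for every vertex~$z$,
\item[{\rm (ii)}] for all $i<t$ and all $u\in S_i$, the set $N_i(u)$ of those
$y\in S_{i+1}$ for which $(u,y)$ is $r$-spread satisfies $\nu(N_i(u))\ge\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
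By deleting edges we may assume that all outdegrees equal~$d$. Apply
Lemma~\ref{lemma:weights} with $a:=4t$. Choose a vertex~$x$ for which
$\beta:=\|\Gamma_x\|^2$ is maximum, and put $\alpha:=2a/d$. Then
\begin{equation}\label{eq:params}
\alpha\le\frac{\beta}{2t},\qquad \frac{\alpha^2}{\beta}\le\frac4d,\qquad 16t^2\beta\le r.
\end{equation}
Define
$$f(z):=\Gamma(x,z),\qquad \nu(z):=\frac{f(z)^2}{\beta},\qquad
\phi(u):=\sum_z\Gamma(u,z)f(z),$$
and let $S_i$ be the set of all vertices~$u$ with $\phi(u)\ge(1-i/t)\beta$. Since
$\phi(x)=\beta$, each~$S_i$ contains~$x$. Clearly $\nu$ is a probability measure, and (i)
follows from $f\le\alpha$ and~(\ref{eq:params}).

Let the \emph{weight} of a walk be the product of the entries of~$P$ along its edges. Thus
$\Gamma(u,y)$ is the total weight of the walks from~$u$ to~$y$. Fix $i<t$ and $u\in S_i$.
We first show that
\begin{equation}\label{eq:early}
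\sum_{y\in S_{i+1}}\Gamma(u,y)f(y)\ge\frac{\beta}{2t}.
\end{equation}
Each walk starting at~$u$ contributes to~$\phi(u)$ its weight times the value of~$f$ at its
last vertex. The walks which lie in~$S_{i+1}$ contribute at most the left-hand side
of~(\ref{eq:early}). Every other walk has a unique initial segment~$W$ which ends at its
first vertex~$z$ outside~$S_{i+1}$. (This segment has at least one edge, as
$u\in S_i\subseteq S_{i+1}$.) The walks with a given such segment~$W$ together contribute
$f(z)+\phi(z)$ times the weight of~$W$. None of these segments extends another one, and the
row sums of~$P$ are at most~$1$, so their total weight is at most~$1$. It follows that
$$\Big(1-\frac it\Big)\beta\le\phi(u)\le
\sum_{y\in S_{i+1}}\Gamma(u,y)f(y)+\alpha+\Big(1-\frac{i+1}{t}\Big)\beta.$$
Together with~(\ref{eq:params}) this gives~(\ref{eq:early}).

Now consider a vertex~$y$ with $\Gamma(u,y)>0$, and choose a walk from~$u$ to~$y$ with
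probability proportional to its weight. The expected number of times that $z$ occurs as an
inner vertex is $\Gamma(u,z)\Gamma(z,y)/\Gamma(u,y)$. So $(u,y)$ is $\rho(y)$-spread, where
$$\rho(y):=\frac{1}{\Gamma(u,y)^2}\sum_z\Gamma(u,z)^2\Gamma(z,y)^2.$$
Summing over all such~$y$ and using the maximality of~$\beta$ we obtain
$$\sum_y\Gamma(u,y)^2\rho(y)\le\sum_z\Gamma(u,z)^2\|\Gamma_z\|^2\le\beta^2.$$
Let $B$ be the set of all~$y$ with $\Gamma(u,y)>0$ and $\rho(y)>16t^2\beta$. Then
$\sum_{y\in B}\Gamma(u,y)^2\le\beta/(16t^2)$. As $\sum_y f(y)^2=\beta$, Cauchy--Schwarz
gives $\sum_{y\in B}\Gamma(u,y)f(y)\le\beta/(4t)$. By~(\ref{eq:params}), every
$y\in S_{i+1}\setminus B$ with $\Gamma(u,y)>0$ lies in~$N_i(u)$. Hence
$$\frac{\beta}{4t}\stackrel{(\ref{eq:early})}{\le}\sum_{y\in N_i(u)}\Gamma(u,y)f(y)
\le\|\Gamma_u\|\sqrt{\beta\,\nu(N_i(u))}\le\beta\sqrt{\nu(N_i(u))},$$
which proves~(ii).
\end{proof}

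It remains to pass from many pairs to all pairs between two sets. For this we allow three
steps instead of one.

\begin{lemma}\label{lemma:step}
In the setting of Lemma~\ref{lemma:dense}, put $\theta:=\eps^3/8$. Let $i\le t-3$ and let
$X\subseteq S_i$ satisfy $\nu(X)\ge\eps/2$. Then there are sets $Y\subseteq X$ and
$X'\subseteq S_{i+3}$ with $\nu(Y)\ge\theta$ and $\nu(X')\ge\eps/2$ which have the
following property. For all $u\in Y$, all $y\in X'$ and every set~$Z$ of vertices with
$|Z|+2\le\theta d/4$ there are distinct vertices $v,w\notin Z$ such that $(u,v)$, $(v,w)$
and $(w,y)$ are $r$-spread.
\end{lemma}
\begin{proof}
Let $u\in X$. Call a vertex~$w$ \emph{poor for~$u$} if
$$\nu\big(\{v\in N_i(u): w\in N_{i+1}(v)\}\big)<\theta,$$
and let $R_u$ be the set of all these vertices. By changing the order of summation we get
$$\sum_{v\in N_i(u)}\nu(v)\,\nu\big(N_{i+1}(v)\cap R_u\big)\le\theta\,\nu(R_u)\le\theta.$$
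Call $v$ \emph{good for~$u$} if $v\in N_i(u)$ and $\nu(N_{i+1}(v)\cap R_u)\le\eps^2/4$. The
vertices in~$N_i(u)$ which are not good have measure at most $4\theta/\eps^2=\eps/2$. So
the good ones have measure at least~$\eps/2$. By averaging there is a vertex~$v_0$ such
that the set~$Y$ of all $u\in X$ for which $v_0$ is good satisfies
$\nu(Y)\ge\eps\nu(X)/2\ge\eps^2/4\ge\theta$.

Put $T:=N_{i+1}(v_0)$, so that $\nu(T)\ge\eps$. For every vertex~$y$ let $T_y$ be the set
of all $w\in T$ with $y\in N_{i+2}(w)$. Let $X'$ be the set of all~$y$ with
$\nu(T_y)\ge\eps\nu(T)/2$. Then $X'\subseteq S_{i+3}$ and
$$\eps\nu(T)\le\sum_y\nu(y)\nu(T_y)\le\nu(X')\nu(T)+\eps\nu(T)/2.$$
Thus $\nu(X')\ge\eps/2$.

Now let $u$, $y$ and $Z$ be as in the statement. By Lemma~\ref{lemma:dense}(i), every set
of measure at least~$\theta$ has at least $\theta d/4\ge|Z|+2$ elements. Since $v_0$ is
good for~$u$, we have $\nu(T_y\setminus R_u)\ge\eps^2/2-\eps^2/4\ge\theta$. So we can
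choose $w\in T_y\setminus(R_u\cup Z)$. As $w$ is not poor for~$u$, we can then choose
$v\in N_i(u)\setminus(Z\cup\{w\})$ with $w\in N_{i+1}(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
Put $d:=2^{31}h^7k$, $t:=3h+1$ and $M:=4hk$, and apply Lemma~\ref{lemma:dense}. Since
$t\le 4h$ we have
\begin{equation}\label{eq:final}
\frac{\theta d}{4}=\frac{d}{2^{17}t^6}\ge M\ \ \ \ \text{and}\ \ \ \
32rM=\frac{2^{14}t^4M}{d}\le 1.
\end{equation}
Pick $x\in S_0$ and put $X_0:=N_0(x)\subseteq S_1$. For $j=0,\dots,h-1$ in turn, apply
Lemma~\ref{lemma:step} to $X_j\subseteq S_{3j+1}$. This gives sets $Y_j\subseteq X_j$ and
$X_{j+1}\subseteq S_{3j+4}$. Put $Y_h:=X_h$. Every~$Y_j$ has measure at least~$\theta$ and
thus has at least~$M$ elements. So we can choose disjoint sets $U_j\subseteq Y_j$ of
size~$k$ for $j=0,\dots,h$. We claim that this sequence is $k$-linked.

Suppose that $k$ forward pairs are given. We treat them one after the other, and we call a
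vertex \emph{new} if it lies outside $U_0\cup\dots\cup U_h$ and has not been chosen before.
Consider a pair $(u,y)$ with $u\in U_i$ and $y\in U_j$. Put $z_i:=u$ and $z_j:=y$, and
choose new vertices $z_q\in Y_q$ for all $i<q<j$. Note that $z_q\in Y_q$ and
$z_{q+1}\in X_{q+1}$ whenever $i\le q<j$. So for each such~$q$ we can use
Lemma~\ref{lemma:step} to choose new vertices $v_q,w_q$ for which
\begin{equation}\label{eq:pairs}
(z_q,v_q),\qquad (v_q,w_q),\qquad (w_q,z_{q+1})
\end{equation}
are $r$-spread. Each forward pair needs at most $3h-1$ new vertices. Including the
sets~$U_j$, the whole process therefore uses at most $(h+1)k+(3h-1)k=M$ vertices. So
by~(\ref{eq:final}) all these choices are possible.

Let $Z$ be the set of all vertices used. There are at most $3hk\le M$ pairs of the
form~(\ref{eq:pairs}). By~(\ref{eq:final}) and Lemma~\ref{lemma:lift} they can be joined by
dipaths whose sets of inner vertices are pairwise disjoint and avoid~$Z$. Concatenating the
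dipaths which belong to the same forward pair gives the required $k$ dipaths.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:subdiv}]
For $i=0,\dots,h$ let $L_i$ be the set of all vertices~$v$ of~$\vH$ such that a longest
dipath ending at~$v$ has $i$ edges. Every edge of~$\vH$ goes from some~$L_i$ to some~$L_j$
with $i<j$. In particular $L_i$ spans no edge, and so $|L_i|\le m$ as there are no isolated
vertices. Apply Theorem~\ref{thm:linked} with $k:=m$ and map each~$L_i$ injectively
into~$U_i$. The edges of~$\vH$ become $m$ forward pairs, and the dipaths which join them
form a subdivision of~$\vH$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}

Here the simple random walk suffices. Instead of changing its transition probabilities, we
confine it to a minimal set from which it is likely to exit at a particular vertex.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $d:=4k$. By deleting edges and passing to a strong component which no edge leaves, we
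may assume that our digraph~$\vG$ is strongly connected and that all outdegrees equal~$d$.
Consider the random walk which always moves to a uniformly chosen outneighbour. For a
set~$W$ of vertices, $x\in W$ and $y\notin W$, let $e_W(x,y)$ be the probability that $y$
is the first vertex outside~$W$ which is visited by the walk starting at~$x$. If $W$
consists of all vertices except~$y$ then $e_W(x,y)=1$. So there is a minimal set~$W$ such
that $e_W(x,y)\ge 2/d$ for some $x\in W$ and $y\notin W$. For this set choose $x$ and~$y$
such that $p:=e_W(x,y)$ is maximum.

Let $\vG'$ be the subdigraph induced by $W\cup\{y\}$, with the edge~$xy$ removed if it is
present. Let $S\subseteq W\setminus\{x\}$ be a smallest set which meets every dipath
from~$x$ to~$y$ in~$\vG'$. By Menger's theorem, $\vG'$ contains $|S|$ internally disjoint
dipaths from~$x$ to~$y$. Let $A$ be the set of all vertices which can be reached from~$x$
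within $W\setminus S$, including~$x$ itself. Then no vertex of $A\setminus\{x\}$ sends an
edge to~$y$. Put $q:=e_A(x,y)$.

A walk from~$x$ which leaves~$W$ at~$y$ must leave~$A$ either at~$y$ or at a vertex
$z\in S$. For every such~$z$ we have $e_A(x,z)<2/d$ by the minimality of~$W$, and
$e_W(z,y)\le p$. Hence
\begin{equation}\label{eq:cut}
p\le q+2|S|p/d.
\end{equation}
If $xy$ is not an edge of~$\vG$ then $q=0$. So $|S|\ge d/2\ge k$ and we are done.

Suppose that $xy$ is an edge. A walk from~$x$ which leaves~$A$ at~$y$ either does so in its
first step, or it first moves to some $u\in A\setminus\{x\}$ and then leaves
$A\setminus\{x\}$ at~$x$. By the minimality of~$W$ we have $e_{A\setminus\{x\}}(u,x)<2/d$.
Thus $q\le 1/d+2q/d$, that is, $q\le 1/(d-2)$. Since $p\ge 2/d$, we conclude
from~(\ref{eq:cut}) that
$$|S|\ge\frac d2\Big(1-\frac qp\Big)\ge\frac{d(d-4)}{4(d-2)}\ge\frac{d-4}{4}=k-1.$$
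Together with the edge~$xy$ this gives $k$ internally disjoint dipaths from~$x$ to~$y$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACHLMT} P.~Aboulker, N.~Cohen, F.~Havet, W.~Lochet, P.F.S.~Moura and
S.~Thomass\'e, Subdivisions in digraphs of large out-degree or large dichromatic number,
\emph{Electronic Journal of Combinatorics}~\textbf{26} (2019), P3.19.
\bibitem{AALO} V.L.~Alev, N.~Anari, L.C.~Lau and S.~Oveis Gharan, Graph clustering using
effective resistance, \emph{Innovations in Theoretical Computer Science (ITCS)}, 2018.
\bibitem{BT96} B.~Bollob\'as and A.~Thomason, Highly linked graphs,
\emph{Combinatorica}~\textbf{16} (1996), 313--320.
\bibitem{BT98} B.~Bollob\'as and A.~Thomason, Proof of a conjecture of Mader, Erd\H{o}s and
Hajnal on topological complete subgraphs, \emph{European Journal of
Combinatorics}~\textbf{19} (1998), 883--887.
\bibitem{BFU} A.Z.~Broder, A.M.~Frieze and E.~Upfal, Static and dynamic path selection on
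expander graphs: a random walk approach, \emph{Random Structures \& Algorithms}~\textbf{14}
(1999), 87--109.
\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz, Problems and results on 3-chromatic hypergraphs
and some related questions, in \emph{Infinite and Finite Sets}, North-Holland, 1975,
609--627.
\bibitem{GSS} L.~Gishboliner, R.~Steiner and T.~Szab\'o, Oriented cycles in digraphs of
large outdegree, \emph{Combinatorica}~\textbf{42} (2022), 1145--1187.
\bibitem{KS96} J.~Koml\'os and E.~Szemer\'edi, Topological cliques in graphs II,
\emph{Combinatorics, Probability and Computing}~\textbf{5} (1996), 79--90.
\bibitem{KN} M.~Krivelevich and R.~Nenadov, Complete minors in graphs without sparse cuts,
\emph{International Mathematics Research Notices} (2021), 8996--9015.
\bibitem{KOY} D.~K\"uhn, D.~Osthus and A.~Young, A note on complete subdivisions in digraphs
of large outdegree, \emph{Journal of Graph Theory}~\textbf{57} (2008), 1--6;
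arXiv:math/0605178.
\bibitem{Lochet} W.~Lochet, Immersion of transitive tournaments in digraphs with large
minimum outdegree, \emph{Journal of Combinatorial Theory, Series B}~\textbf{134} (2019),
350--353.
\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge
University Press, 2016.
\bibitem{Mader67} W.~Mader, Homomorphieeigenschaften und mittlere Kantendichte von Graphen,
\emph{Math.~Annalen}~\textbf{174} (1967), 265--268.
\bibitem{Mader72} W.~Mader, Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen
gen\"ugend gro\ss er Kantendichte, \emph{Abh.~Math.~Sem.~Univ.~Hamburg}~\textbf{37} (1972),
86--97.
\bibitem{Mader85} W.~Mader, Degree and local connectivity in digraphs,
\emph{Combinatorica}~\textbf{5} (1985), 161--165.
\bibitem{Mader95} W.~Mader, Existence of vertices of local connectivity $k$ in digraphs of
large outdegree, \emph{Combinatorica}~\textbf{15} (1995), 533--539.
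\bibitem{Mader96} W.~Mader, On topological tournaments of order 4 in digraphs of
outdegree~3, \emph{Journal of Graph Theory}~\textbf{21} (1996), 371--376.
\bibitem{T85} C.~Thomassen, Even cycles in directed graphs, \emph{European Journal of
Combinatorics}~\textbf{6} (1985), 85--89.
\bibitem{ZC} H.~Zhang and P.~Cheng, Sharp digirth bounds for $C(k,k)$-subdivisions in
digraphs, preprint (2026), arXiv:2611.00720.
\end{thebibliography}
\end{document}
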